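# Integrable hierarchies for the descendant Gromov–Witten theory of toric Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth toric Calabi–Yau threefold, we show that the all-genus equivariant descendant potential gives an explicit tau function of the multicomponent KP hierarchy. The discrete times are translations by equivariant divisor classes. In the quasi-projective case, associated bilinear identities and the divisor equation determine all descendant invariants from those of degree zero. Without compact divisors, and at integral weights, the hierarchy becomes a rational reduction of 2D Toda. We prove in all genera Brini's conjecture for the resolved conifold and the conjecture of Brini, Carlet, Romano and Rossi for local orbifold lines.

## 1. Introduction

### 1.1 Previous results

The descendant theory of a point is governed by KdV [K], and that of $\mathbb P^1$ by Toda [OP]. Brini [B] raised the problem of finding such hierarchies for toric Calabi–Yau threefolds. He conjectured that the full descendant potential of the resolved conifold, with the anti-diagonal action, is a tau function of the Ablowitz–Ladik hierarchy. Brini, Carlet, Romano and Rossi [BCRR] extended the conjecture to local orbifold lines $X_{a,b}$ and rational reductions of 2D Toda. These papers prove their conjectures in genus at most one.

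The following results are known in all genera.

* **The conifold.** Takasaki [Ta] treated a melting crystal model, and Alim and Saha [AS] treated the primary potential. Motivated by Brini's conjecture, Liu, Yang, Zhang and Zhou [LYZZ2] conjectured identities between the potentials of the conifold and of $\mathbb P^1$. Xiong, Yu and Zhou [XYZ] recently proved the anti-diagonal identity and a Hodge-twisted diagonal one. Together with [LQZ, LWZ], this links this one target indirectly to Ablowitz–Ladik.
* **$\mathbb C^3$.** Its theory is governed by the fractional Volterra hierarchy [LYZZ1].
* **Open strings.** Multicomponent KP integrability of the open partition function, completed by fermion fluxes, was predicted in [ADKMV] and established through [DZ, WYZ1, WYZ2].
* **Topological recursion.** It computes toric invariants [FLZ2] and is KP integrable, after a non-perturbative completion on curves of positive genus [ABDKS]. Guo, Ji and Zhang [GJZ] conjectured multicomponent KP integrability for descendant potentials attached to spectral curves. They proved it for curves with one boundary point and meromorphic $x$.

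We treat the full closed descendant potential of every smooth toric Calabi–Yau threefold. The main new point is that a fermion flux is exactly a translation of this potential by an equivariant divisor class, for arbitrary values of all descendant times. The KP equations therefore close on the potential itself. A linear relation among divisor classes then gives the conjectured reductions.

### 1.2 Notation

Let $X$ be given by a unimodular triangulation of a simple lattice polygon, not necessarily convex. Lattice points correspond to toric divisors $D_i$, and triangles to fixed points $\sigma$. Interior sides correspond to compact curves $e$, the *edges*, with normal bundles $\mathcal O(k_e)\oplus\mathcal O(-2-k_e)$. Boundary sides correspond to noncompact curves $\alpha$, the *legs*, which we order counterclockwise.

Let $T$ be the two-dimensional Calabi–Yau torus, $K$ the fraction field of $H_T^*(\mathrm{pt})$, and $(\,,)$ the equivariant Poincaré pairing.

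A *flag* $h$ is a triangle together with one of its sides. Number its corners $1,2,3$ counterclockwise, with $1$ opposite that side. Put $w_i=c_1^T(D_i)|_\sigma$, so that $w_1+w_2+w_3=0$. The tangent weight along $h$ is $u_h=w_1$. For $L=\sum l_iD_i$ with $l_i\in\mathbb Z$, put $n_h(L)=l_2-l_3$. The two flags $h,\bar h$ of an edge $e$ have opposite values $\pm n_e(L)$.

For $t(\psi)=\sum t_k\psi^k$, the descendant partition function is
$$Z(t)=\exp\sum_{g,r,\beta}\frac{(-\epsilon^2)^{g-1}Q^\beta}{r!}\,\langle t(\psi),\dots,t(\psi)\rangle_{g,r,\beta}.$$
It is defined by localization, with one variable $Q_e$ for each edge. Introduce variables $s_{h,d}$ for $d\ge1$. With $z=u_h/d$, set
$$f(s)=\sum_{h,d}s_{h,d}\frac{\gamma_{h,d}}{z-\psi},\qquad \gamma_{h,d}=\frac{\prod_{i=1}^{d-1}(w_3+iz)}{d!\,z^d}\,[\sigma].\tag{1}$$
These insertions are also evaluated by localization. On a contributing fixed locus, $\psi$ is nilpotent or equals $-u_{h'}/d'$ for a flag $h'$ at $\sigma$, so $z-\psi$ is invertible.

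We use the usual unstable genus-zero conventions
$$\Big\langle\frac{\gamma}{z-\psi}\Big\rangle=z(\gamma,1),\quad \Big\langle\frac{\gamma}{z-\psi},t\Big\rangle=(\gamma,t(-z)),\quad \Big\langle\frac{\gamma}{z-\psi},\frac{\gamma'}{z'-\psi}\Big\rangle=\frac{(\gamma,\gamma')}{z+z'}.$$
The last bracket is zero for classes at different fixed points. Define
$$\mathcal Z(t;s)=Z(t+\epsilon f)\,\exp\Big(-\epsilon^{-1}\langle f\rangle-\epsilon^{-1}\langle f,t\rangle-\tfrac12\langle f,f\rangle\Big).$$
All series are formal in $t,s,Q^{1/2}$, with coefficients in $K((\epsilon))$.

### 1.3 Results

**Theorem A.** Let $\chi$ be any character of the lattice $\bigoplus\mathbb ZD_i/\mathbb Z\sum D_i$. Let $n=(n_\alpha)$ and $s$ be supported on the legs. For every $t$,
$$\tau_n(s)=\sum_{L:\ n_\alpha(L)=n_\alpha}\chi(L)\prod_e\big((-1)^{k_e}Q_e\big)^{n_e(L)^2/2}\ \mathcal Z\big(t+\epsilon\,c_1^T(L);s\big)\tag{2}$$
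is a tau function of the multicomponent KP hierarchy, with one component for each leg.

The sum runs over a coset of the lattice of compact divisors and converges $Q$-adically. If every fixed point lies on a leg, as for local curves and local toric surfaces, the KP times span a $\psi$-adically dense set of descendant directions.

Let $X_{a,b}$ be the total space of $\mathcal O(-\sigma)\oplus\mathcal O(-\sigma')$ over the projective line with orbifold points $\sigma,\sigma'$ of orders $a,b$. We prove a version of Theorem A for it as well. Its two stacky fibres count as $a$ and $b$ legs, and its other two legs are denoted $+$ and $-$.

**Theorem B.** (i) Let $m\in\mathbb Z\setminus\{-a,-b\}$. Specialize the weights of $X_{a,b}$ so that, at $\sigma$, the coarse base has tangent weight $m$ and $\mathcal O(-\sigma')$ has weight $1$. There are constants $C_j\in\mathbb C^*$ such that, for every $t$,
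$$C_j\,Q^{j^2/2}\,\mathcal Z(t+j\epsilon\cdot1;\,s_+,s_-),\qquad j\in\mathbb Z,$$
is a 2D Toda tau function. After a constant rescaling of $L_2$, its Lax operators satisfy
$$L_1^{a+m}=\Lambda^mAB^{-1},\qquad L_2^{b+m}=BA^{-1}\Lambda^{-m}.\tag{3}$$
Here $\Lambda$ shifts $j$ by one, $A=\Lambda^a+\dots+A_0$, and $B=1+B_1\Lambda^{-1}+\dots+B_b\Lambda^{-b}$.

(ii) Let $X$ be smooth without compact divisors, and specialize the weights so that all leg weights are nonzero integers. Choose any two legs $\pm$. Among the other legs, let $a$ and $-b$ be the sums of the positive and of the negative weights. Define $m$ by $u_+=-(a+m)$. Then the 2D Toda solution given by (2) and the legs $\pm$ satisfies (3), again after rescaling $L_2$.

Equation (3) defines the $m$-generalized rational reduction of bidegree $(a,b)$ in [BCRR], so part (i) proves their conjecture. The case $a=b=1$, $m=0$ is the Ablowitz–Ladik hierarchy [BCR], which gives **Brini's conjecture in all genera**. In that case the Ablowitz–Ladik flows are combinations of stationary descendant flows. The remaining times are arbitrary and generate commuting symmetries, as for $\mathbb P^1$. With $H$ the hyperplane class, we obtain in particular
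$$Z(t+\epsilon H)\,Z(t-\epsilon H)+Q\,Z(t+\epsilon)\,Z(t-\epsilon)=Z(t)^2\tag{4}$$
on the whole big phase space.

**Theorem C.** For smooth $X$, any four distinct toric curves, compact or not, give a bilinear identity (18) for $\mathcal Z$. If $X$ is quasi-projective, these identities and the divisor equation recursively determine $Z$ from its degree-zero part.

We use the Witten–Kontsevich theorem, the quantum Riemann–Roch formula, virtual localization, and standard facts about KP and Toda. Deriving Hirota equations from KdV at critical points is an idea of Givental [G2]; compare [ABDKS]. Lemma 3 adapts computations of [E, FLZ2]. Lemma 2 is a form of the gluing principle of [ADKMV, DZ, WYZ2].

## 2. The multicomponent KP hierarchy

Fix a finite ordered set of indices $h$, with lattice basis vectors $\delta_h$, and write $|n|=\sum n_h$. Let $[y]_h$ be the point with $s_{h,d}=y^d/d$ and all other coordinates zero. On families $\tau=(\tau_n(s))$ define
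$$(V_h^\pm(y)\tau)_n(s)=(-1)^{\sum_{h'<h}n_{h'}}\,y^{\pm n_h}\,e^{\mp\sum_d s_{h,d}y^{-d}}\,\tau_{n\pm\delta_h}(s\pm[y]_h).$$
These are free fermions [KvL]. Their only nonzero anticommutators are $\{V_h^+(y),V_h^-(y')\}=\sum_{k\in\mathbb Z}y^ky'^{-k-1}$. Put
$$\Omega=\sum_h\operatorname{Res}_y V_h^+(y)\otimes V_h^-(y)\,dy.$$
A *tau function* is a family supported on $|n|=0$ with $\Omega(\tau\otimes\tau)=0$. Directly from the definition, tau functions are preserved by:

* multiplication by a character of $n$, or by the exponential of a linear form in $s$;
* products, with the index sets concatenated;
* reordering the indices, with a factor $(-1)^{n_hn_{h'}}$ for each inverted pair.

**Lemma 1.** Let $\tau$ be a tau function and $v=V_k^-(y')\tau$ for any index $k$. For $\alpha<\beta<\gamma$,
$$\tau_{n+\delta_\alpha}v_{n+\delta_\beta+\delta_\gamma}-\tau_{n+\delta_\beta}v_{n+\delta_\alpha+\delta_\gamma}+\tau_{n+\delta_\gamma}v_{n+\delta_\alpha+\delta_\beta}=0.$$

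*Proof.* Evaluate $\Omega(\tau\otimes\tau)$ at $(n,s)$ and $(n',s')=(n+\delta_\alpha+\delta_\beta+\delta_\gamma-\delta_k,\ s-[y']_k)$. Up to sign, the term with index $h$ is the residue of
$$y^{n_h-n_h'}(1-y'/y)^{\delta_{hk}}\,\tau_{n+\delta_h}(s+[y]_h)\,\tau_{n'-\delta_h}(s'-[y]_h).$$
This residue vanishes unless $h\in\{\alpha,\beta,\gamma\}$. In that case it equals $(-y')^{\delta_{hk}}\tau_{n+\delta_h}(s)\tau_{n'-\delta_h}(s')$. Restoring the signs gives the identity, up to a common invertible factor. ∎

Let $h<\bar h$ be the first two indices, and let $\kappa$ be a formal variable. Define
$$\mathcal D=\exp\Big(-\sum_d\frac{\kappa^d}{d}\,\partial_{s_{h,d}}\partial_{s_{\bar h,d}}\Big),\qquad (P\tau)_n=\sum_{r\in\mathbb Z}(-\kappa)^{r^2/2}\,\mathcal D\tau_{(r,-r,n)}\Big|_{s_h=s_{\bar h}=0}.$$

**Lemma 2.** We have $(P\otimes P)\Omega=\Omega'(P\otimes P)$, where $\Omega'$ involves only the remaining indices. In particular, $P$ preserves tau functions.

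*Proof.* The operator $P$ commutes with the remaining $V^\pm$. From $\mathcal Ds_{h,d}=(s_{h,d}-\kappa^d\partial_{s_{\bar h,d}}/d)\mathcal D$ we get
$$(PV_h^\pm(y)\tau)_n=\sum_r(-\kappa)^{r^2/2}y^{\pm r}\,(\mathcal D\tau_{(r\pm1,-r,n)})\big(s\pm[y]_h\pm[\kappa/y]_{\bar h}\big).\tag{5}$$
The formula for $PV_{\bar h}^\pm(\kappa/y)$ has the same argument, with index $(r,-r\pm1,n)$ and with $(-y/\kappa)^{\pm r}$ in place of $y^{\pm r}$. Shifting $r$ by $\pm1$ gives
$$PV_{\bar h}^\pm(\kappa/y)=(-\kappa)^{-1/2}\,y\,PV_h^\pm(y).$$
So if the $h$ term of $(P\otimes P)\Omega$ has integrand $F(y)$, the $\bar h$ term has integrand $-\kappa y^{-2}F(\kappa/y)$. The two residues cancel. All sums converge $\kappa$-adically. ∎

## 3. One chart

### 3.1 Hodge integrals

Consider the chart $[\mathbb C^2/\mathbb Z_a]\times\mathbb C$, with weights $w_1,w_2,w_3$ of sum zero. The smooth case is $a=1$. Its Chen–Ruan cohomology $\mathcal H$ has basis $1_j$, $j\in\mathbb Z/a$. Here $1_0=1$, and $1_j$ has ages $(j/a,1-j/a,0)$ for $0<j<a$. As an algebra,
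$$\mathcal H=K[p]/(p^a-w_1/w_2),\qquad 1_j=w_2p^j\quad(0<j<a).$$
The trace is $1/(aw_1w_2w_3)$ on $1$ and zero on the twisted classes. Write $1_j^\vee$ for the dual basis.

Over $\bar K$ let $\pi_i$ be the idempotents. Put $\Delta_i=1/(\pi_i,\pi_i)$ and $\mathsf C=\sum\Delta_i\,\pi_i\otimes\pi_i$. With $B_k$ the Bernoulli polynomials, define
$$M(z)1_j=\exp\Big(\sum_{k\ge1}\frac{(-1)^{k+1}z^k}{k(k+1)}\Big[\frac{B_{k+1}(j/a)}{w_1^k}+\frac{B_{k+1}(1-j/a)}{w_2^k}+\frac{B_{k+1}(0)}{w_3^k}\Big]\Big)1_j,$$
$$W(z,z')=\frac{(M(z)\otimes M(z')-1)\,\mathsf C}{z+z'}.$$
Let $Z_i$ be the Witten–Kontsevich partition function of the $\pi_i$ component of its argument, with genus weight $(-\epsilon^2\Delta_i)^{g-1}$. The quantum Riemann–Roch formula [G1, Ts, FLZ1] gives the partition function of the chart:
$$Z_\sigma(t)=\Big(e^{\frac{\epsilon^2}2W(\partial,\partial)}\prod_iZ_i\Big)(\hat t\,),\qquad \hat t=M(\psi)t(\psi)+\psi(1-M(\psi))1.\tag{6}$$

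### 3.2 A rational curve

On the $p$-line put
$$dx=aw_1\frac{dp}p+w_3\,d\log(1+p^a),\qquad \vartheta=-\frac{dp}{w_3p},\qquad \eta_j=\frac{p^{j-1}dp}{1+p^a}\quad(1\le j\le a).$$
The flags of the chart are the poles of $dx$. Flag $1$ is $p=0$, flag $2$ is $p=\infty$, and the roots of $p^a=-1$ are $a$ flags for the third axis. Their weights $u_h$ are the residues $aw_1$, $aw_2$ and $w_3$. Choose local coordinates with $dx=u_h\,dy_h/y_h$, asymptotic to $-p$, $1/p$ and $1+p^{-a}$ respectively.

The zeros $o_i$ of $dx$ are the roots of $p^a=w_1/w_2$. Thus $\mathcal H$ is the algebra of functions on these zeros. Call a form *logarithmic* if its only poles are simple poles at flags. The forms $dx,\eta_1,\dots,\eta_a$ are a basis of such forms.

For logarithmic $\eta$, let $c(\eta)\in\mathcal H$ be the restriction of $\eta/\vartheta$ to the $o_i$. Then $c(\eta_j)=w_2p^j$. By the residue theorem, $\sum_i\operatorname{Res}_{o_i}\eta\vartheta/dx$ equals $1/(aw_1w_2w_3)$ for $\eta=\vartheta$, and vanishes for $\eta=\eta_j$ with $j<a$. It is therefore the trace of $c(\eta)$. Hence
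$$\Delta_i^{-1}=\operatorname{Res}_{o_i}\vartheta^2/dx.$$

For $|n|=0$, let $c(n)$ be the class of the logarithmic form with residues $n_h$. If $n_3$ is the sum of the $n_h$ over the third axis, then
$$c(n)=n_3w_1-n_1w_3+(\text{a complex linear combination of twisted classes}).\tag{7}$$
The twisted part vanishes when those $n_h$ are all equal.

Choose a Möbius coordinate $q$ in which all flags $q_h$ and all $o_i$ are finite. Put
$$\xi(q)=\sum_i\frac{\pi_i}{(\vartheta/dq)(o_i)\,(o_i-q)}.$$
Then $c(n)=\sum n_h\xi(q_h)$. Comparing poles gives
$$(\xi,c(\eta))=-\eta/dx+\text{const}.\tag{8}$$
The function $dq/dx$ is a quadratic polynomial plus $\sum_i1/(x''(o_i)(q-o_i))$. Taking its divided difference gives
$$(\partial_x+\partial_{x'})\log(q-q')\equiv-(\xi(q),\xi(q'))\tag{9}$$
modulo sums of functions of one variable.

Define $\gamma_{h,d}=u_h[y_h^d]\xi$, and use it to define $f(s)$ and $\mathcal Z_\sigma$ as in §1.2. By (8),
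$$(\gamma_{h,d},c(\eta))=-\operatorname{Res}_{q_h}y_h^{-d}\eta.\tag{10}$$
Since $y_1=-p(1+p^a)^{w_3/u_1}$, the binomial theorem gives, with $z=u_1/d$,
$$\gamma_{1,d}=(-1)^{d+\lceil d/a\rceil}\,\frac{\prod_{0<i<d/a}(w_3+iz)}{\prod_{0<i\le d/a}iz}\;1_d^\vee.\tag{11}$$
For $a=1$, the Möbius map that permutes the flags cyclically carries $dx$, the $y_h$ and (7) to the data of the cyclically relabelled chart. So (11) agrees with (1) for all three flags.

### 3.3 Formal Laplace integrals

Regard $D=(n,s)$ as a formal divisor of degree $|n|$. It acts on germs at the flags by
$$D(F)=\sum_h\Big(n_hF(q_h)+\sum_dd\,s_{h,d}\,[y_h^d]F\Big).$$
We also allow $D\pm q$, which adds or subtracts evaluation at a variable point $q$. If $y_h(q)=y$, this is $(n\pm\delta_h,\,s\pm[y]_h)$. Put
$$E_D(q)=\exp D\big(\log(q-\cdot)\big),\qquad f_D(\psi)=D\Big(\sum_{k\ge0}\psi^k\partial_x^k\xi\Big).$$
For $D=(n,s)$ of degree zero, $f_D=c(n)+f(s)$.

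At $o_i$ choose the coordinate $\zeta_i$ with $x-x(o_i)=\Delta_i\zeta_i^2/2$ and $d\zeta_i=\vartheta$ at $o_i$. Write
$$\log\frac{q(\zeta_j')-q(\zeta_i)}{(\zeta_j'-\zeta_i)^{\delta_{ij}}}=\text{const}+g_{ji}(\zeta_j')+g_{ij}(\zeta_i)+G_{ji}(\zeta_j',\zeta_i),\tag{12}$$
where $g_{ij}(0)=0$ and $G_{ji}$ is divisible by both variables.

On collections of Laurent germs of forms at the $o_i$, define a linear map by
$$I_z(\zeta_i^{2k}d\zeta_i)=(2k-1)!!\,(-z/\Delta_i)^k\,\pi_i,\qquad I_z(\zeta_i^{2k+1}d\zeta_i)=0\qquad(k\in\mathbb Z).$$
This is the normalized formal integral against $e^{x/z}$. It satisfies $I_z(dF)=-z^{-1}I_z(F\,dx)$.

**Lemma 3.**

1. $I_z(\eta)=M(z)c(\eta)$ for logarithmic $\eta$.
2. $I_z(d\log E_D)=M(z)f_D(z)$ if $\deg D=0$.
3. $(I_z\otimes I_{z'})(d\,d'G)=W(z,z')$.

*Proof.* (1) Both sides vanish on $dx$. By the $\mathbb Z_a$ symmetry, $I_z(\eta_j)=r_j(z)c(\eta_j)$ for a scalar series $r_j=1+O(z)$. Its coefficients are algebraic in the weights, so we may take $w_1,w_2>0$. By Laplace's method, $r_j$ is the normalized asymptotic series, as $z\to0^+$, of
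$$\int_0^\infty e^{x/z}\eta_j=\frac{\Gamma(w_1/z+j/a)\,\Gamma(w_2/z+1-j/a)}{a\,\Gamma(1-w_3/z)}.$$
Stirling's series gives the stated eigenvalue of $M(z)$.

(2) By (8) and part (1), $I_z(d(\xi,\gamma))=z^{-1}M(z)\gamma$ for $\gamma\in\mathcal H$. Also $I_z(d\,\partial_xF)=-z^{-1}I_z(dF)$. Put $F_z(q)=I_z(d\log(\cdot-q))$. Applying $I_z\circ d$ to one variable of (9) gives
$$(1-z\partial_x)F_z=M(z)\xi+\text{const}.$$
Invert $1-z\partial_x$ and apply $D$, which kills constants.

(3) We have $(\partial_x+\partial_{x'})\log(\zeta_i-\zeta_i')=-1/(\Delta_i\zeta_i\zeta_i')$ and $I_z(d\zeta_i^{-1})=-\Delta_i\pi_i/z$. Apply $I\circ d$ in both variables and use (9) and (12). This gives
$$\Big(\frac1z+\frac1{z'}\Big)(I_z\otimes I_{z'})(d\,d'G)=\frac{(M(z)\otimes M(z')-1)\,\mathsf C}{zz'}.\qquad∎$$

### 3.4 The chart is a tau function

**Proposition 4.** For every $t$, the family $\tau^\sigma_n(s)=C_\sigma(n)\,\mathcal Z_\sigma(t+\epsilon c(n);s)$, $|n|=0$, is a tau function, where
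$$C_\sigma(n)=\prod_{h<h'}(q_h-q_{h'})^{n_hn_{h'}}\prod_h\Big(\frac{dq}{dy_h}(0)\Big)^{n_h^2/2}.$$
For $a=1$ one can take $C_\sigma=1$.

*Proof. Step 1: a Gaussian formula.* Let $S=(S_i(\zeta_i))$ be a collection of power series, with constant terms discarded. Put
$$\Theta(S)=\prod_iZ_i\big(\hat t+\epsilon I_\psi(dS)\big).$$
Since $\hat t=O(\psi^2)$ at $t=0$, dimension counting shows that each coefficient of $\Theta$ in $\epsilon$ and $t$ is a polynomial in the coefficients of $S$.

The Witten–Kontsevich theorem with genus weight $\hbar^{2g-2}$ gives a KP tau function in times $S_k$ under the substitution $t_k=\hbar\rho^{2k+1}(2k+1)!!\,S_{2k+1}$, for any $\rho\neq0$. Take $\hbar^2=-\epsilon^2\Delta_i$, $\rho^2=-1/\Delta_i$ and $\hbar\rho=\epsilon$. This is the substitution in $\Theta$, up to translation by $\hat t$. Hence, for all $S,S'$,
$$\operatorname{Res}_\zeta\,e^{S_i(\zeta)-S_i'(\zeta)}\,\Theta(S+\ell_\zeta)\,\Theta(S'-\ell_\zeta)\,d\zeta=0,\tag{13}$$
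where $\ell_\zeta=\log(1-\zeta_i/\zeta)$ is placed in the $i$-th component.

Let $\varphi=(\varphi_i(\zeta_i))$ be the formal centred Gaussian field with covariance $G$. Thus the expectation $\mathbb E$ is defined on polynomials by Wick's rule. Expand $\log E_D$ at the $o_i$ and put $\Phi(D)=\mathbb E\,\Theta(\varphi+\log E_D)$. By (6) and Lemma 3,
$$\Phi(D)=Z_\sigma(t+\epsilon f_D)\qquad\text{if }\deg D=0.$$

For $\deg D=-1$ and $\deg D'=1$, consider
$$\omega=\frac{E_D(q)}{E_{D'}(q)}\,\Phi(D+q)\,\Phi(D'-q)\,dq.$$
Each coefficient of $\omega$ is a rational form with poles only at the flags and the $o_i$. It is regular at $q=\infty$ because $E_D/E_{D'}=O(q^{-2})$.

*Step 2: the residue at $o_i$ vanishes.* Let $\zeta=\zeta_i(q)$ and $g=(g_{ji})_j$. By (12), the Taylor series of $\log(\cdot-q)$ is $G(\cdot,\zeta)+g+\ell_\zeta$, up to constants. The Gaussian shift formula is
$$\mathbb E\,F(\varphi\pm G(\cdot,\zeta))=e^{-G_{ii}(\zeta,\zeta)/2}\,\mathbb E\big[e^{\pm\varphi_i(\zeta)}F(\varphi)\big].$$
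Restricting (12) to the diagonal gives $dq=\text{const}\cdot e^{G_{ii}(\zeta,\zeta)+2g_{ii}(\zeta)}d\zeta$. So $\omega$ is a constant times the expectation of the integrand of (13), taken at
$$S=\varphi+g+\log E_D,\qquad S'=\varphi'-g+\log E_{D'},$$
with $\varphi,\varphi'$ independent. Its residue is zero.

*Step 3: the residues at the flags.* For $h\le h'$ put
$$J_{hh'}=\log\frac{q(y_h)-q(y'_{h'})}{(y_h-y'_{h'})^{\delta_{hh'}}},$$
and extend $J$ symmetrically. Define $\tilde\tau(D)=e^{\frac12(D\otimes D)J}\Phi(D)$ in degree zero. For $y=y_h(q)$ we have $e^{J_{hh}(y,y)}dy=dq$ and
$$e^{D(J(q,\cdot))}=(-1)^{\sum_{h'<h}n_{h'}}\,y^{-n_h}\,e^{\sum_ds_{h,d}y^{-d}}\,E_D(q).$$
Therefore
$$(V_h^+(y)\tilde\tau)(D)\,(V_h^-(y)\tilde\tau)(D')\,dy=e^{\frac12(D\otimes D+D'\otimes D')J}\,\omega.$$
The prefactor does not depend on $h$. By Step 2 and the residue theorem, $\tilde\tau$ is a tau function.

*Step 4: the unstable terms.* The function $(\partial_x+\partial_{x'})\log(y_h-y_h')=1/u_h$ is constant, so $J$ also satisfies (9). Compare Taylor coefficients, using $\partial_xy_h^d=y_h^d/z$ and $|n|=0$. This gives
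$$e^{\frac12(D\otimes D)J}=C_\sigma(n)\exp\big(-\langle f,c(n)\rangle-\tfrac12\langle f,f\rangle\big).\tag{14}$$
Thus $\tau^\sigma$ differs from $\tilde\tau$ by the exponential of a linear form in $s$.

Finally, let $a=1$ and write $q_{ij}=q_i-q_j$ for the differences of the three flags. The values of $dq/dy_h$ are $q_{12}q_{13}/q_{23}$, $q_{12}q_{23}/q_{13}$ and $q_{13}q_{23}/q_{12}$. The exponent of $q_{12}$ in $C_\sigma$ is $n_1n_2+(n_1^2+n_2^2-n_3^2)/2=0$, and likewise for $q_{13}$ and $q_{23}$. ∎

## 4. Gluing the charts

Let $X$ be smooth or equal to $X_{a,b}$. Let an edge $e$ join charts $\sigma,\sigma'$ of orders $a,b$, labelled so that $e$ is axis $1$ in both. The normal bundle is a sum of two line bundles whose weights at $(\sigma,\sigma')$ are $(w_3,w_2')$ and $(w_2,w_3')$. With $u=aw_1=-bw_1'$, we have
$$w_3+w_3'=(k_e+1)u,$$
where we set $k_e=-1$ for $X_{a,b}$. Define $\mathcal D_e$ and $P_e$ as in §2, with $\kappa_e=(-1)^{k_e+1}Q_e$.

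**Lemma 5.** With variables $s$ on all flags,
$$\mathcal Z(t;s)=\Big(\prod_e\mathcal D_e\Big)\prod_\sigma\mathcal Z_\sigma(t|_\sigma;s).$$

*Proof.* Virtual localization [GP, L] writes the left side as a graph sum. Its vertices carry the correlators of the charts, with the unstable conventions of §1.2. With $z=u/d$, a degree $d$ cover of $e$ contributes the pair of insertions
$$-\epsilon^2\,\frac{Q_e^d}{d}\,\mathcal E_d\ \frac{1_d^\vee}{z-\psi}\otimes\frac{1_d^\vee}{-z-\psi}.$$
Here $\mathcal E_d$ is the inverse Euler class of the moving part of $H^0-H^1$ of the pulled-back tangent bundle. Since $\partial_{s_{h,d}}$ inserts $\epsilon\gamma_{h,d}/(z-\psi)$, it suffices to prove
$$\mathcal E_d\,1_d^\vee\otimes1_d^\vee=(-1)^{d(k_e+1)}\,\gamma_{h,d}\otimes\gamma_{\bar h,d}.\tag{15}$$

The tangent line of $e$ has moving weights $iz$ for $0<i\le d/a$ and $-iz$ for $0<i\le d/b$. These give the denominators in (11).

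Consider a normal line bundle with weights $w,w'$ and ages $\theta,\theta'$. Put $\lambda=w/z-\theta$ and $\lambda'=w'/z+\theta'$. Its contribution is $z^{\lambda'-\lambda-1}\Gamma(\lambda')/\Gamma(\lambda+1)$.

Write $r=\lceil d/a\rceil$, $r'=\lceil d/b\rceil$, $\mu=w_3/z$ and $\mu'=w_3'/z$. The two normal bundles have $(\lambda,\lambda')=(\mu,\,r'-\mu')$ and $(-r-\mu,\,\mu')$. By the reflection formula, their joint contribution is
$$z^{r+r'-2}\frac{\Gamma(r'-\mu')\Gamma(\mu')}{\Gamma(1+\mu)\Gamma(1-r-\mu)}=-\frac{\sin\pi\mu}{\sin\pi\mu'}\,(-1)^{r+r'}\prod_{i=1}^{r-1}(w_3+iz)\prod_{i=1}^{r'-1}(w_3'-iz).$$
As $\mu+\mu'=d(k_e+1)$, we have $-\sin\pi\mu/\sin\pi\mu'=(-1)^{d(k_e+1)}$. Now (15) follows from (11). ∎

A *flux* $N$ assigns integers to all flags, with sum zero at each $\sigma$ and opposite values $\pm N_e$ on each edge. Let $c(N)$ be the class whose restriction to $\sigma$ is $c(N|_\sigma)$.

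**Theorem 6.** There is a function $C$ on fluxes, the exponential of a complex quadratic polynomial, such that for every character $\chi$ and every $t$,
$$\tau_n(s)=\sum_{N|_{\rm legs}=n}\chi(N)\,C(N)\prod_eQ_e^{N_e^2/2}\ \mathcal Z(t+\epsilon c(N);s)$$
is a tau function with one component for each leg.

*Proof.* Start with the tau function $\prod_\sigma\tau^\sigma$. Extend $\chi$ to all integer vectors on the flags and multiply by it. Reorder the flags so that the two flags of each edge are consecutive and the legs come last. Apply all the $P_e$, and use Lemmas 2 and 5. This gives the formula with
$$C(N)=(-1)^{\varsigma(N)}\prod_\sigma C_\sigma(N|_\sigma)\prod_e\big((-1)^{k_e}\big)^{N_e^2/2},$$
where $\varsigma(N)$ is the sum of $N_hN_{h'}$ over the inverted pairs. ∎

**Proof of Theorem A.** For smooth $X$, fluxes are the $1$-cocycles of a triangulated disc. They are therefore exactly the vectors $n(L)$. By (7),
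$$c(n(L))|_\sigma=(l_1-l_2)w_1-(l_2-l_3)w_3=\sum_il_iw_i=c_1^T(L)|_\sigma.$$
Since $C_\sigma=1$, it remains to show that $(-1)^\varsigma$ is a character.

Work modulo $2$. For an order on the flags put $\mathsf B(N,N')=\sum_{h'<h}N_hN'_{h'}$. The polarization of $\varsigma$ is $\mathsf B_{\rm old}+\mathsf B_{\rm new}$.

Let $N'=n(L')$. Orient the side of each flag counterclockwise in its triangle, and let $l'(h)$ be the coefficient of $L'$ at its initial corner. For the sides of any polygon in counterclockwise order, telescoping and $\sum N_h=0$ give
$$\sum_{h'<h}N_hN'_{h'}=\sum_hN_h\,l'(h).$$
Apply this to each triangle. The two flags of an edge start at opposite ends, so
$$\mathsf B_{\rm old}=\sum_eN_eN_e'+\sum_\alpha N_\alpha\,l'(\alpha).$$
Applying it to the boundary polygon gives the same expression for $\mathsf B_{\rm new}$. Hence $\varsigma$ is additive. ∎

**Lemma 7.** Let $\nu\in\operatorname{Lie}T$ be a point at which no leg weight vanishes. Let $t$ range over non-localized equivariant cohomology, and let $s$ be supported on the legs. Then the coefficients of $\mathcal Z(t+\epsilon c(N);s)$ are regular at $\nu$. Thus Theorem 6 can be specialized at $\nu$.

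*Proof.* The class $c(N)$ is non-localized. For smooth $X$ it is $c_1^T(L)$. For $X_{a,b}$, (7) shows that its untwisted parts at $\sigma$ and $\sigma'$ agree modulo $u$.

If $u_h(\nu)\ne0$, then (1) or (10) shows that $\gamma_{h,d}$ is a combination of the non-localized classes $1_j^\vee$ with regular coefficients. By (14), the part of $\langle f,f\rangle$ involving such flags is regular too.

At most one axis of each chart has weight zero at $\nu$, so the edges of weight zero are disjoint. In Lemma 5, apply their operators $\mathcal D_e$ first. The resulting factors are of two kinds.

* A single chart with three nonzero weights. Its Hodge integrals are regular at $\nu$.
* The union of two charts along an edge of weight zero. Its invariants are integrals over the proper moduli spaces of maps to that curve. The normal weights and the numbers $z$ are nonzero at $\nu$, and $\nu$ acts trivially on these moduli spaces. So the inverse Euler class and the insertions $1/(z-\psi)$ are regular.

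The remaining operators $\mathcal D_e$ do not depend on the weights. ∎

## 5. Proof of Theorem B

The graph of charts and edges is now a tree. Each $n$ with $|n|=0$ extends to a unique flux, whose class we denote by $c(n)$. Take $\chi=1$, specialize at $\nu$, and invert the $Q_e$. Then $\tau_n$ consists of one term and is invertible.

For $X_{a,b}$, the leg $+$ is axis $2$ at $\sigma$ and has weight $-(a+m)$. The leg $-$ is axis $2$ at $\sigma'$ and has weight $b+m$. There are also $a$ legs of weight $1$ and $b$ legs of weight $-1$. By (7), $c(\delta_+-\delta_-)=1$. So the numbers $a,b,m$ of part (i) agree with those of part (ii), and we prove both parts together.

**Periodicity.** The integers $n^0_h=u_h(\nu)$ form a flux. By (7),
$$c(n^0)|_\sigma=w_3(\nu)\,u_1-u_1(\nu)\,w_3.$$
Crossing an edge replaces $(u_1,w_3)$ by $(-u_1,\,(k_e+1)u_1-w_3)$, which leaves this expression unchanged. So $c(n^0)$ is a multiple of the unit, and it vanishes at $\nu$. Consequently
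$$\tau_{n+n^0}/\tau_n\ \text{ is a constant times a character of }n,\text{ independent of }t\text{ and }s.\tag{16}$$

**Wave functions.** Reorder the legs so that $+,-$ come first, and put
$$\Psi^\pm_n=(V^-_\pm(y)\tau)_{n+\delta_+}\big/\tau_n.$$
Let $\Lambda$ translate $n$ by $\delta_+-\delta_-$. Set the variables of all other legs equal in the two factors of $\Omega(\tau\otimes\tau)=0$. What remains is the two-component KP identity, which is the bilinear form of 2D Toda [UT]. On the line $n=j(\delta_+-\delta_-)$, its wave functions are
$$\Psi^+=y^{-j-1}e^{\sum s_{+,d}y^{-d}}(1+O(y)),\qquad \Psi^-=-(-y)^je^{\sum s_{-,d}y^{-d}}\big(\tau_{\Lambda n}/\tau_n+O(y)\big).$$
Let $L_1$ and $L_2$ be the unique Laurent series in $\Lambda^{-1}$ and $\Lambda$, respectively, with $L_1\Psi^+=y^{-1}\Psi^+$ and $L_2\Psi^-=y^{-1}\Psi^-$. By [UT],
$$\partial_{s_{+,d}}L_i=[(L_1^d)_{\ge0},L_i],\qquad \partial_{s_{-,d}}L_i=[(L_2^d)_{<0},L_i].$$
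By (16), there is a nonzero constant $c_0$, possibly involving $Q$, such that
$$\Psi^+_{n+n^0}=y^{a+m}\Psi^+_n,\qquad \Psi^-_{n+n^0}=c_0\,y^{-b-m}\Psi^-_n.$$

**Factorization.** For another leg $\gamma$, let $T_\gamma$ translate $n$ by $\delta_\gamma-\delta_+$. Lemma 1 for the triple $+<-<\gamma$ gives, for both wave functions,
$$\Psi_n=\Psi_{\Lambda T_\gamma n}-U_\gamma(n)\,\Psi_{T_\gamma n},\qquad U_\gamma(n)=\frac{\tau_{\Lambda n}\,\tau_{T_\gamma n}}{\tau_n\,\tau_{\Lambda T_\gamma n}}.\tag{17}$$
Summing over legs other than $\pm$, put
$$\mu=\sum_{u_\gamma>0}u_\gamma(\delta_\gamma-\delta_+),\qquad \mu'=\sum_{u_\gamma<0}|u_\gamma|(\delta_\gamma-\delta_+),\qquad \hat\Psi_n=\Psi_{n+\mu}.$$
Iterating (17) gives
$$\Psi_n=(A\hat\Psi)_n,\qquad \Psi_{n+\mu-\mu'}=(\Lambda^bB\hat\Psi)_n,$$
with $A$ and $B$ of the required form. The constant term of $A$ is, up to sign, a product of values of the $U_\gamma$, so it is invertible.

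Since $\mu-\mu'=n^0+(b+m)(\delta_+-\delta_-)$, the second relation says $\Lambda^m\Psi_{\bullet+n^0}=B\hat\Psi$. Expand $B^{-1}$ in $\Lambda^{-1}$ and $A^{-1}$ in $\Lambda$. Eliminating $\hat\Psi^+$ and $\hat\Psi^-$ gives
$$L_1^{a+m}=AB^{-1}\Lambda^m,\qquad c_0L_2^{b+m}=\Lambda^{-m}BA^{-1}.$$
Replace $A,B$ by $\Lambda^{-m}A\Lambda^m,\ \Lambda^{-m}B\Lambda^m$. Absorb $c_0$ by rescaling $L_2$ and the times $s_{-,d}$. This is (3). ∎

**The conifold.** Take $a=b=1$ and $m=0$. In counterclockwise order the legs are $+,\alpha,-,\beta$. By (7),
$$c(\delta_+-\delta_-)=1,\qquad c(\delta_\alpha-\delta_+)=c(\delta_\beta-\delta_-)=H.$$
Formula (2) reads $\tau_n=(-Q)^{(n_++n_\alpha)^2/2}\mathcal Z(t+\epsilon c(n);s)$. With $s_\alpha=s_\beta=0$, formula (1) becomes
$$f(s)=-\sum_{d\ge1}d\,H\Big(\frac{s_{+,d}}{1+d\psi}+\frac{s_{-,d}}{1-d\psi}\Big).$$
Write $Z[\gamma]=Z(t+\epsilon f(s)+\epsilon\gamma)$. After reordering the legs, (17) gives the Ablowitz–Ladik solution $L_1=AB^{-1}$, $L_2=BA^{-1}$ with
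$$A=\Lambda+\frac{Z[1]\,Z[H]}{Z[0]\,Z[1+H]},\qquad B=1+Q\,\frac{Z[1]\,Z[H-1]}{Z[0]\,Z[H]}\,\Lambda^{-1}.$$

Finally, apply Lemma 1 in the counterclockwise order to the legs $+,\alpha,-$, with $k=\beta$ and $n=-\delta_\beta$. The leading coefficient in $y'$ is
$$-Q\,Z[1-H]^2+Q\,Z[1]\,Z[1-2H]+Q^2\,Z[-H]\,Z[2-H]=0.$$
Dividing by $Q$ and translating $t$ gives (4).

## 6. Proof of Theorem C

**The identities.** Let $\tau^\circ$ be the reordered product $\prod_\sigma\tau^\sigma$, and let $P=\prod_eP_e$. For an operator $O$ put $\langle\!\langle O\rangle\!\rangle=(PO\tau^\circ)_0(0)$. Take flags $h_1,\dots,h_4$ on four distinct curves, and write $V_i^\pm=V_{h_i}^\pm(y_i)$.

The anticommutation relations and $\Omega(\tau^\circ\otimes\tau^\circ)=0$ give
$$\Omega(V_2^-\tau^\circ\otimes V_1^+V_3^+V_4^-\tau^\circ)=\tau^\circ\otimes V_2^-V_1^+V_3^+V_4^-\tau^\circ-V_2^-V_1^+\tau^\circ\otimes V_3^+V_4^-\tau^\circ+V_2^-V_3^+\tau^\circ\otimes V_1^+V_4^-\tau^\circ.$$
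Apply $P\otimes P$ and set all leg variables to zero. By Lemma 2, the left side becomes a sum of residues of power series, so it vanishes. Hence
$$\langle\!\langle1\rangle\!\rangle\,\langle\!\langle V_2^-V_1^+V_3^+V_4^-\rangle\!\rangle=\langle\!\langle V_2^-V_1^+\rangle\!\rangle\langle\!\langle V_3^+V_4^-\rangle\!\rangle-\langle\!\langle V_2^-V_3^+\rangle\!\rangle\langle\!\langle V_1^+V_4^-\rangle\!\rangle.\tag{18}$$

This is an identity for $\mathcal Z$ alone. Indeed, by (5) and Lemma 5, a bracket of operators $V_i^{m_i}$, with $m_i=\pm1$, equals
$$\sum_N\pm\prod_e(-\kappa_e)^{N_e^2/2}\prod_iy_i^{m_iN_{h_i}}\ \mathcal Z\Big(t+\epsilon c\big(N+\textstyle\sum_im_i\delta_{h_i}\big);\ \sum_im_i\big([y_i]_{h_i}+[\kappa_{e_i}/y_i]_{\bar h_i}\big)\Big).$$
Here $N$ vanishes on the legs, has opposite values on each edge, and makes $N+\sum m_i\delta_{h_i}$ sum to zero at each fixed point. The edge containing $h_i$ is $e_i$, and the $\bar h_i$ term is omitted if $h_i$ is a leg. The signs are the ordering signs of §2.

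**The recursion.** Write $\log Z=\sum Q^\beta F_\beta$. Fix $\beta\ne0$ and suppose the $F_{\beta'}$ of smaller total degree are known. Let $\partial_\sigma$ be the derivative in $t_0$ along the idempotent of $\sigma$.

For $\sigma\ne\sigma'$, choose $h_1,h_2$ at $\sigma$ and $h_3,h_4$ at $\sigma'$ on four distinct curves. This is possible because two triangles share at most one side. By (7), $\gamma=c(\delta_{h_1}-\delta_{h_2})$ and $\gamma'=c(\delta_{h_3}-\delta_{h_4})$ are nonzero multiples of the two idempotents.

In the last product of (18), $N=0$ does not occur. Taking the constant term of (18) in the $y_i$ therefore gives
$$Z(t)\,Z(t+\epsilon\gamma+\epsilon\gamma')=Z(t+\epsilon\gamma)\,Z(t+\epsilon\gamma')+R.$$
Every term of $R$ is a product of two $s$-derivatives of translates of $\mathcal Z$, multiplied by a nonconstant monomial in the $Q_e^{1/2}$. The relative sign of the two displayed products is fixed by setting $Q=0$.

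Divide by $Z(t+\epsilon\gamma)Z(t+\epsilon\gamma')$, take logarithms, and extract the coefficient of $Q^\beta$. This expresses
$$(e^{\epsilon\partial_\gamma}-1)(e^{\epsilon\partial_{\gamma'}}-1)F_\beta$$
through terms of smaller degree. The operator $(e^{\epsilon\partial}-1)/(\epsilon\partial)$ is invertible. So $\partial_\sigma\partial_{\sigma'}F_\beta$ is determined for all $\sigma\ne\sigma'$.

Let $L$ be an equivariant lift of an ample class, so that $L\cdot\beta>0$. The divisor equation is
$$\partial_LF_\beta=(L\cdot\beta+\mathcal N_L)F_\beta,\qquad \mathcal N_L=\sum_{k\ge0}(L\,t_{k+1})\cdot\partial_{t_k}.$$
The operator $L\cdot\beta+\mathcal N_L$ is invertible, by induction on the total power of $\psi$. It also commutes with every $\partial_\sigma$. Choose the lift with $L|_\sigma=0$. Then
$$(L\cdot\beta+\mathcal N_L)\,\partial_\sigma F_\beta=\sum_{\sigma'\ne\sigma}L|_{\sigma'}\,\partial_{\sigma'}\partial_\sigma F_\beta.$$
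This determines every $\partial_\sigma F_\beta$, and hence $\partial_LF_\beta$. A final use of the divisor equation determines $F_\beta$. ∎
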